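\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Stab}{\mathrm{Stab}}

\title{Optimality of the Regular Simplex for Gaussian Quantization\\ and Application to Noise Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal quadratic quantizers of the standard normal distribution on $\R^d$ at every sufficiently large level $K\le d+1$: they are exactly the centered regular simplices of one explicit size. To our knowledge, no level $K\ge4$ had been settled in dimension $d\geq2$. The proof rests on a lower bound for the distortion function which holds at every level and reduces the problem to an inequality in one real variable. We also show that the Hessian matrix of the distortion function is positive definite transversally to the rotations. This gives a convergence rate for $K$-means centers under Wasserstein perturbations of the normal distribution. As an application, we prove the Standard Simplex Conjecture of Isaksson and Mossel for every sufficiently large number of cells and every sufficiently small positive correlation, uniformly in the dimension. The threshold on $K$ is an absolute constant, which we do not compute.
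\end{abstract}

\noindent\emph{keywords:} Distortion function, Gaussian maxima, $K$-means, Noise stability, Optimal quantization, Regular simplex.

\section{Introduction}

In $K$-means clustering, or equivalently in quadratic optimal quantization, a probability distribution $\nu$ on $\R^d$ with a finite second moment is summarized by $K$ points. The quality of a \emph{quantizer} $x=(x_1,\dots,x_K)\in(\R^d)^K$ is measured by the \emph{distortion function}
\[
\D_{K,\nu}(x)=\int_{\R^d}\min_{1\le i\le K}|\xi-x_i|^2\,\nu(d\xi).
\]
We write $(e^*_{K,\nu})^2$ for its minimum and $G_K(\nu)$ for the set of its minimizers, the \emph{optimal quantizers} at level $K$. Much is known about their existence and asymptotics (see \cite{GL00}), but they have rarely been identified in dimension $d\ge2$.

The most basic example is $\mu=\mathcal N(0,\mathbf I_d)$. When $K\le d+1$ there is an obvious candidate. Let $S$ be the maximum of $K\geq2$ independent $\mathcal N(0,1)$ variables, and set
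\begin{equation}\label{simplex}
a=\frac{K}{K-1}\,\E S,\qquad
\Sigma_K=\Big\{x\in(\R^d)^K:\ \langle x_i,x_j\rangle=a^2\Big(\delta_{ij}-\frac1K\Big)\text{ for all }i,j\Big\}.
\end{equation}
The elements of $\Sigma_K$ are the centered regular simplices of edge length $a\sqrt2$. They form one orbit of the orthogonal group, and their distortion is $d-\frac{K-1}{K}a^2$. The \emph{simplex problem} for Gaussian quantization asks whether
\begin{equation}\label{conj}
G_K(\mu)=\Sigma_K\qquad\text{whenever } d\ge K-1 .
\end{equation}
The case $K=2$ is classical. Small levels have been studied numerically since \cite{GK82} (see also \cite{Flu90,PP03}), and the level $K=3$ is the subject of the recent paper \cite{GoL26}.

The problem can also be stated for partitions. Let $(A_1,\dots,A_K)$ be a Borel partition of $\R^d$ into sets of positive measure, and let $z_i=\int_{A_i}\xi\,\mu(d\xi)$. The quantizer $x_i=z_i/\mu(A_i)$ has distortion at most $d-\sum_i|z_i|^2/\mu(A_i)$, so \eqref{conj} implies
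\begin{equation}\label{partition}
\sum_{i=1}^K\frac{|z_i|^2}{\mu(A_i)}\le\frac{K-1}{K}\,a^2 .
\end{equation}
Symmetry alone does not decide such questions. Without the denominators, the simplex partition is not optimal for $K\ge4$ \cite{KN09}. In the Gaussian channel with an average energy constraint, the regular simplex is not always the best code \cite{Ste94}.

For cells of equal measure, \eqref{partition} is the first order case of a well known conjecture. Let $Z,Z'$ be independent with law $\mu$. The \emph{noise stability} of a partition at correlation $\rho\in(0,1)$ is the probability that $Z$ and $\rho Z+\sqrt{1-\rho^2}Z'$ fall in the same cell. The \emph{Standard Simplex Conjecture} \cite{IM12} asserts that, among partitions into $K\le d+1$ cells of measure $1/K$, it is maximized by the Vorono\"i partition of a centered regular simplex. This is the Gaussian form of the ``Plurality is Stablest'' conjecture. It holds for $K=2$ \cite{Bor85}, and for $K=3$ with small $\rho$ \cite{Hei14,HT21}. Its analogue for unequal measures is false \cite{HMN16}. We are not aware of a proof for any $K\ge4$ and any $\rho>0$.

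The closest earlier result is the recent solution of the Weak Simplex Conjecture. We denote by $\phi$ and $\Phi$ the standard normal density and distribution function.

\begin{thm*}[Mulgund \cite{Mul26}]
Let $R$ be a $K\times K$ correlation matrix such that $R-\frac1K\mathbf 1\mathbf 1^T$ is positive semidefinite, and let $Y\sim\mathcal N(0,R)$. Then $\PP(\max_iY_i\le t)\ge\Phi(t)^K$ for every $t\in\R$.
\end{thm*}

It follows that the regular simplex is the best quantizer \emph{among those whose points all have the same norm}. The difficulty in \eqref{conj} is that the norms are free, so that both the variances and the means of the competing Gaussian variables vary.

Our convergence rate and our application to noise stability follow Liu and Pag\`es \cite{LP20}. They first bound the \emph{performance} $\D_{K,\nu}(x)-\min\D_{K,\nu}$ through a comparison that is uniform in $x$. They then use the Hessian matrix of $\D_{K,\nu}$ to turn a small performance into closeness to an optimal quantizer. As they point out, their second step does not apply to $\mu$, because of its invariance under rotations. We adapt this step to $\mu$. For \eqref{conj} itself we need a lower bound for the distortion, and we derive it from the method of \cite{Mul26}.

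\smallskip
We prove the following. There is an absolute constant $K_0$ such that, for $K\ge K_0$ and $d\ge K-1$:
\begin{enumerate}[(a)]
\item $G_K(\mu)=\Sigma_K$, so that $(e^*_{K,\mu})^2=d-\frac{K}{K-1}(\E S)^2$ (Theorem \ref{main});
\item if $\W_2(\mu_n,\mu)\to0$ and $x^{(n)}\in G_K(\mu_n)$, then for $n$ large enough
\[
\mathrm{dist}(x^{(n)},\Sigma_K)^2\le 8K^2\big[e^*_{K,\mu}\W_2(\mu_n,\mu)+\W_2^2(\mu_n,\mu)\big],
\]
where $\W_2$ is the quadratic Wasserstein distance (Theorem \ref{rate});
\item the Standard Simplex Conjecture holds for $0<\rho\le\rho_0(K)$, where $\rho_0(K)>0$ does not depend on $d$ (Theorem \ref{ssc}).
\end{enumerate}
We do not settle \eqref{conj} for the finitely many levels $4\le K<K_0$. For each of them, Theorem \ref{general} gives a sufficient condition in one real variable, which we have not verified.

\subsection{Properties of the distortion function and of the truncated normal law}

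We use three results from \cite{LP20}. In (i) and (ii), the measures have a finite second moment and at least $K$ points in their support, $\W_2(\mu_n,\mu)\to0$, and $x^{(n)}\in G_K(\mu_n)$.

\begin{thm*}[\cite{LP20}, Theorem 2.1 and Proposition 3.1; (i) is due to Pollard \cite{Pol82}]\leavevmode
\begin{enumerate}[(i)]
\item The sequence $(x^{(n)})$ is bounded and its limit points belong to $G_K(\mu)$.
\item $\D_{K,\mu}(x^{(n)})-\min\D_{K,\mu}\le4e^*_{K,\mu}\W_2(\mu_n,\mu)+4\W_2^2(\mu_n,\mu)$.
\item $\D_{K,\mu}$ is of class $C^2$ on the set of quantizers with distinct points. Its Hessian matrix satisfies
\begin{equation}\label{hessian}
\tfrac12H(x)u^{\otimes2}=\sum_i\mu(V_i)|u_i|^2-\sum_{i<j}\int_{V_i\cap V_j}\frac{\big(\langle\xi-x_i,u_i\rangle-\langle\xi-x_j,u_j\rangle\big)^2}{|x_i-x_j|}\,\varphi(\xi)\,\lambda^{ij}(d\xi).
\end{equation}
Here $V_i$ is the Vorono\"i cell of $x_i$, $\varphi$ is the density of $\mu$, and $\lambda^{ij}$ is the Lebesgue measure on the hyperplane bisecting $[x_i,x_j]$.
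\end{enumerate}
\end{thm*}

From now on $\D=\D_{K,\mu}$. Expanding the square gives
\begin{equation}\label{gain}
\D(x)=d-2\Gamma(x),\qquad\Gamma(x)=\E\max_i\big(\langle Z,x_i\rangle-\tfrac12|x_i|^2\big).
\end{equation}
Except in Section \ref{secssc}, $c$ and $C$ denote positive absolute constants whose values may change from line to line.

For $s\in\R$, let
\[
r(s)=\frac{\phi(s)}{\Phi(s)},\qquad b(s)=s+r(s),\qquad v(s)=1-r(s)b(s).
\]
A standard normal variable conditioned to be at most $s$ has mean $-r(s)$ and variance $v(s)\in(0,1)$. We have $r'=-rb$ and $b'=v$. The usual expansion of Mills' ratio gives $b\sim1/|s|$ and $v\sim b^2$ at $-\infty$, while $b-s\to0$ and $v\to1$ at $+\infty$. Thus $b$ is an increasing bijection from $\R$ onto $(0,\infty)$. For $t=b(s)$ we set
\[
L(t)=\log\Phi(s)+\tfrac12r(s)^2,\qquad y(t)=-\log\Phi(s),
\]
and we put $L(t)=-\infty$ for $t\le0$.

\begin{lemma}\label{lemL}
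The function $L$ is increasing and concave on $(0,\infty)$, with $L(0+)=-\infty$ and $L(+\infty)=0$. Moreover, for $t=b(s)$:
\begin{enumerate}[(i)]
\item $L'(t)=r(s)$ and $\kappa(t):=-L''(t)/L'(t)\le C(t+1/t)$;
\item $0<-L(t)\le y(t)\le L'(t)/t$, and $y(t)\ge c/t^2$ if $t\le1$;
\item $t\mapsto y(t)e^{t^2/2}$ is non-increasing.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative of $L(b(s))$ is $r-r^2b=rv$, so $L'(t)=r=(1-v)/t$ and $\kappa(t)=t/v$. This gives the first assertions and (i). Since $b$ is increasing, $y(t)=\int_s^\infty r\le t^{-1}\int_s^\infty rb=r(s)/t$. Since $L<0$, we also have $y(t)\ge r^2/2=(1-v)^2/(2t^2)$, and (ii) follows. Finally $y'(t)=-r/v\le-t\,y(t)$, which is (iii).
\end{proof}

The variable $S$ has density $K\phi\,\Phi^{K-1}=K\Phi^Kr$. An integration by parts gives $\E S=(K-1)\E\,r(S)$. Hence, with $B=b(S)$,
\begin{equation}\label{mean}
\E B=K\,\E\,r(S)=a.
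\end{equation}
The variable $Ky(B)=-\log\Phi(S)^K$ is standard exponential. We set $\zeta=\log(Ky(B))$, so that $\E e^{\theta|\zeta|}$ is finite and independent of $K$ for $\theta<1$. We define $\alpha$ by $Ky(\alpha)=1$, and we let $\chi=B-a$.

\begin{lemma}\label{lemB}
As $K\to\infty$, we have $a\to\infty$ and $a^2/K\to0$. For $K$ large enough, $|a^2-\alpha^2|\le C$, $K\le e^{\alpha^2}$, and
\[
|\chi|\le\frac{C(1+|\zeta|)}{a},\qquad\chi^2\le C(1+|\zeta|),\qquad B+\frac1B\le Ca\,e^{|\zeta|/2}.
\]
\end{lemma}

\begin{proof}
It is classical that $\E S\sim\sqrt{2\log K}$. By Lemma \ref{lemL}(iii), $|B^2-\alpha^2|\le2|\zeta|$. Therefore $|B-\alpha|\le2|\zeta|/\alpha$ and $(B-\alpha)^2\le2|\zeta|$. Taking expectations gives $|a-\alpha|\le C/\alpha$, and the bounds on $a^2-\alpha^2$, $\chi$ and $B$ follow. Lemma \ref{lemL}(ii) gives $1/B\le1+C\sqrt{y(B)}\le1+Ce^{\zeta/2}$. Finally $1/K=y(\alpha)\ge1-\Phi(\alpha)\ge e^{-\alpha^2}$ for large $\alpha$.
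\end{proof}

\section{General case}

We first prove a lower bound for the distortion function at an arbitrary level, and then specialize it to large levels. The starting point is a lower bound for the Gaussian measure of a polyhedron. It is the tilting argument of \cite{Mul26}, written for unequal thresholds, and we prove it in Appendix A.

\begin{lemma}\label{poly}
Let $n_1,\dots,n_K$ be unit vectors in $\R^N$, let $t_1,\dots,t_K\in\R$, and let $Z\sim\mathcal N(0,\mathbf I_N)$. For every $h\in\R^N$,
\[
\PP\big(\langle Z,n_i\rangle\le t_i\text{ for all }i\big)\ge\exp\Big(\sum_iL\big(t_i-\langle h,n_i\rangle\big)-\tfrac12|h|^2\Big).
\]
If the right-hand side is positive and the $n_i$ are not orthonormal, the inequality is strict.
\end{lemma}

For $\sigma,t>0$, define
\[
\beta_\sigma(t)=\frac{at}{\sigma}+\frac{\sigma^2-a^2}{2\sigma},\qquad
\Delta_\sigma(t)=L(\beta_\sigma(t))-L(t),\qquad A(t)=1-(K-1)L(t),
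\]
and
\begin{equation}\label{defJ}
J_K(\sigma)=\E\bigg[\frac{\max\{\Delta_\sigma(B),-A(B)\}}{L'(B)}\bigg]
=K\int_\R\Phi(s)^K\max\{\Delta_\sigma(b(s)),-A(b(s))\}\,ds .
\end{equation}
The integral converges absolutely, since $A(b(s))=O(s^2)$ at $-\infty$ and $L$ has Gaussian decay at $+\infty$. Note that $J_K(a)=0$.

\begin{theorem}[Non-asymptotic lower bound for the distortion]\label{general}
Let $K\ge2$, $d\ge1$ and $x\in(\R^d)^K$. Set $\sigma_i=(|x_i|^2+a^2/K)^{1/2}$. Then
\begin{equation}\label{lower}
\D(x)\ge d-\frac{K-1}{K}a^2+\frac{2a}{K}\sum_{i=1}^KJ_K(\sigma_i).
\end{equation}
The inequality is strict unless $\langle x_i,x_j\rangle=-a^2/K$ for all $i\ne j$, and it is an equality if $x\in\Sigma_K$.
\end{theorem}

\begin{proof}
Let $\tau=a/\sqrt K$ and let $Z_0\sim\mathcal N(0,1)$ be independent of $Z$. The vectors $n_i=(x_i,\tau)/\sigma_i\in\R^{d+1}$ have norm one. They are orthonormal exactly when $\langle x_i,x_j\rangle=-a^2/K$ for $i\neq j$. Put
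\[
M=\max_i\big(\langle Z,x_i\rangle+\tau Z_0-\tfrac12\sigma_i^2\big),\qquad M^*=aS-\tfrac12a^2 .
\]
Then $\Gamma(x)=\E M+\tau^2/2$, whereas $\E M^*+\tau^2/2=\frac{K-1}{2K}a^2$. If $x\in\Sigma_K$, then $M$ and $M^*$ have the same law, which gives the last assertion. In general, by \eqref{gain},
\begin{equation}\label{cdf}
\D(x)-d+\frac{K-1}{K}a^2=2(\E M^*-\E M)=2a\int_\R\Big[\PP\big(M\le as-\tfrac12a^2\big)-\Phi(s)^K\Big]ds .
\end{equation}

Fix $s$ and write $t=b(s)$. We apply Lemma \ref{poly} with
\[
t_i=\frac{as-a^2/2+\sigma_i^2/2}{\sigma_i},\qquad h=\big(0,-\sqrt K\,r(s)\big).
\]
We have $t_i-\langle h,n_i\rangle=\beta_{\sigma_i}(t)$ and $|h|^2/2=K(L(t)-\log\Phi(s))$. Hence
\begin{equation}\label{product}
\PP\big(M\le as-\tfrac12a^2\big)\ge\Phi(s)^K\exp\Big(\sum_i\Delta_{\sigma_i}(t)\Big).
\end{equation}
If the $n_i$ are not orthonormal, this inequality is strict for all large $s$. Next,
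\begin{equation}\label{lin}
\exp\Big(\sum_i\Delta_{\sigma_i}(t)\Big)\ge1+\sum_i\max\{\Delta_{\sigma_i}(t),-A(t)\}.
\end{equation}
Indeed, if no term is truncated, this is $e^w\ge1+w$. Otherwise one term equals $-A(t)$ and each of the others is at most $-L(t)$, so the right-hand side is non-positive. Inserting \eqref{product} and \eqref{lin} in \eqref{cdf} completes the proof.
\end{proof}

The angles between the points no longer appear in \eqref{lower}, and the norms appear separately. It remains to study one function of one variable. The next proposition is proved in Appendix B.

\begin{proposition}\label{propJ}
For $K$ large enough and every $\sigma>0$,
\[
J_K(\sigma)\ge\frac ca\,\min\{(\sigma-a)^2,1\}.
\]
\end{proposition}

\begin{theorem}[Optimality of the regular simplex]\label{main}
There is an absolute constant $K_0$ such that, for $K\ge K_0$, $d\geq1$ and $x\in(\R^d)^K$,
\[
\D(x)\ge d-\frac{K-1}{K}a^2,
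\]
with equality if and only if $x\in\Sigma_K$. In particular \eqref{conj} and \eqref{partition} hold for $K\ge K_0$.
\end{theorem}

\begin{proof}
The inequality follows from Theorem \ref{general} and Proposition \ref{propJ}. Equality forces $\sigma_i=a$ for all $i$ and $\langle x_i,x_j\rangle=-a^2/K$ for $i\ne j$, which means that $x\in\Sigma_K$. The converse is the last assertion of Theorem \ref{general}.
\end{proof}

\begin{remark}
The same argument proves \eqref{conj} at any level $K$ for which $J_K>0$ on $[a/\sqrt K,\infty)\setminus\{a\}$.
\end{remark}

\section{Hessian matrix at the regular simplex}

Let $d\ge K-1$. We identify $\HH=\{\xi\in\R^K:\sum_l\xi_l=0\}$ with a subspace of $\R^d$. For $\xi\in\R^d$, we denote by $\xi_\HH$ its projection on $\HH$ and by $\xi_1,\dots,\xi_K$ the coordinates of $\xi_\HH$. Let $x^*\in\Sigma_K$ be the simplex in $\HH$ given by $\langle\xi,x_i^*\rangle=a\xi_i$. Its Vorono\"i cells are $V_i=\{\xi_i=\max_l\xi_l\}$.

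The Hessian matrix $H(x^*)$ vanishes along the rotations. A vector $u\in(\R^d)^K$ is orthogonal to $\Sigma_K$ at $x^*$ exactly when the operator $N=\sum_iu_i\otimes x_i^*$ is symmetric. We increase $K_0$ if necessary so that the following holds.

\begin{proposition}\label{prophess}
Let $K\ge K_0$. If $u$ is orthogonal to $\Sigma_K$ at $x^*$, then $H(x^*)u^{\otimes2}\ge2K^{-2}|u|^2$.
\end{proposition}

\begin{proof}
Let $\bar u=\frac1K\sum_iu_i$ and $w_i=u_i-\bar u$. We have $Nx_i^*=a^2w_i$, and $N$ is symmetric and vanishes on $\HH^\perp$. So $w_i\in\HH$, and the matrix $w=(w_{il})$ of their coordinates is symmetric with zero row sums. Also $|u|^2=|w|^2+K|\bar u|^2$. We write $\theta_i$ for the $i$-th coordinate of $\bar u_\HH$.

We view $Z_\HH$ as the projection of a standard normal vector of $\R^K$. By \eqref{mean}, the measure $|x_i^*-x_j^*|^{-1}\varphi\,\lambda^{ij}$ on $V_i\cap V_j$ has total mass $a^{-1}\int\phi^2\Phi^{K-2}=K^{-2}$. After normalization, it can be described as follows. Draw $\tilde S$ with density proportional to $\phi^2\Phi^{K-2}$. Given $\tilde S$, the differences $\xi_l-\xi_i$, $l\ne i,j$, are independent with mean $-b(\tilde S)$ and variance $v(\tilde S)$.

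On $V_i\cap V_j$,
\[
\langle\xi-x_i^*,u_i\rangle-\langle\xi-x_j^*,u_j\rangle=\sum_{l\ne i,j}(\xi_l-\xi_i)(w_{il}-w_{jl})-a(w_{ii}-w_{jj})-a(\theta_i-\theta_j),
\]
and $\sum_{l\ne i,j}(w_{il}-w_{jl})=-(w_{ii}-w_{jj})$. Set $\bar v=\E\,v(\tilde S)$ and $\omega=\E(b(\tilde S)-a)^2$. The mean square of the above expression is then at most
\[
\bar v\sum_{l\ne i,j}(w_{il}-w_{jl})^2+2\omega(w_{ii}-w_{jj})^2+2a^2(\theta_i-\theta_j)^2 .
\]
We sum over $i<j$ and use
\[
\sum_{i<j}\sum_{l\ne i,j}(w_{il}-w_{jl})^2=(K-1)|w|^2-K\sum_iw_{ii}^2 .
\]
Since $\bar v\le1$, formula \eqref{hessian} gives
\begin{equation}\label{hessbound}
\tfrac12H(x^*)u^{\otimes2}\ge\frac{|w|^2}{K^2}+\frac{\bar v-2\omega}{K}\sum_iw_{ii}^2+\Big(1-\frac{2a^2}{K}\Big)|\bar u|^2 .
\end{equation}

The law of $\tilde S$ has density $Kr/a$ with respect to the law of $S$. An integration by parts gives $\E\,r(S)^2=\frac{2}{K-2}\E[S\,r(S)]$, so that $\|Kr(S)/a\|_2\le C\|S\|_2/a\le C$. By the Cauchy--Schwarz inequality and Lemma \ref{lemB},
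\[
\omega\le C\|\chi\|_4^2\to0,\qquad 1-\bar v\le C\|1-v(S)\|_2\to0 .
\]
For large $K$ we therefore have $\bar v\ge2\omega$ and $1-2a^2/K\ge1/K$, and \eqref{hessbound} gives the result.
\end{proof}

\begin{theorem}[Convergence rate of optimal quantizers]\label{rate}
Let $K\ge K_0$ and $d\ge K-1$. For every $x$ in a neighbourhood of $\Sigma_K$,
\begin{equation}\label{growth}
\D(x)-\min\D\ge\frac{1}{2K^2}\,\mathrm{dist}(x,\Sigma_K)^2 .
\end{equation}
Moreover, let $(\mu_n)$ be probability measures with a finite second moment such that $\W_2(\mu_n,\mu)\to0$, and let $x^{(n)}\in G_K(\mu_n)$. Then, for $n$ large enough,
\[
\mathrm{dist}(x^{(n)},\Sigma_K)^2\le8K^2\big[e^*_{K,\mu}\W_2(\mu_n,\mu)+\W_2^2(\mu_n,\mu)\big].
\]
\end{theorem}

\begin{proof}
After a rotation, $x^*$ is a point of $\Sigma_K$ nearest to $x$, so that $u=x-x^*$ is orthogonal to $\Sigma_K$ at $x^*$. By Proposition \ref{prophess} and the continuity of $H$, we have $H(x')u^{\otimes2}\ge K^{-2}|u|^2$ for $x'$ close enough to $x^*$. Since $\nabla\D(x^*)=0$, Taylor's formula gives \eqref{growth}.

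For large $n$, the support of $\mu_n$ has at least $K$ points. By Pollard's theorem and Theorem \ref{main}, $\mathrm{dist}(x^{(n)},\Sigma_K)\to0$. We conclude by combining \eqref{growth} with the performance bound (ii) of \cite{LP20}.
\end{proof}

\section{Equal measure case}\label{secssc}

In this section $K\ge K_0$ is fixed, and $c$ and $C$ may depend on $K$ but not on $d$. We identify a partition with the vector $f=(f_1,\dots,f_K)$ of the indicator functions of its cells, and we write $f^*$ for the partition $(V_i)$. Let
\[
T_\rho h(\xi)=\E\,h\big(\rho\xi+\sqrt{1-\rho^2}Z\big),
\]
and let $f^{(k)}$ be the component of $f$ in the $k$-th Hermite level. With norms and inner products taken in $L^2(\mu)$, the noise stability is
\[
\Stab_\rho(f)=\langle f,T_\rho f\rangle=\sum_{k\ge0}\rho^k\|f^{(k)}\|^2 .
\]

\begin{theorem}[Standard Simplex Conjecture for small correlation]\label{ssc}
Let $K\ge K_0$. There is $\rho_0(K)>0$ with the following property. If $0<\rho\le\rho_0(K)$, $d\ge K-1$, and $f$ is a partition of $\R^d$ into $K$ cells of measure $1/K$, then
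\[
\Stab_\rho(f)\le\Stab_\rho(f^*).
\]
Equality holds only if $f$ is an orthogonal image of $f^*$, up to a null set.
\end{theorem}

The proof treats $\Stab_\rho$ as a perturbation of the quantization problem. A uniform bound shows that the centroids of a competitor have a small performance, and \eqref{growth} then absorbs the higher Hermite levels. We need two lemmas, which are proved in Appendix C. We write $\|h\|_{1,2}^2=\int(h^2+|\nabla h|^2)\,d\mu$.

\begin{lemma}\label{trace}
Let $n$ be a unit vector, let $U\subset\R^d$ be a Borel set, and let $h$ be locally Lipschitz. Then
\[
\int_U|h|\,d\mu\le C\|h\|_{1,2}\Big(\int_U\min\{|\langle\xi,n\rangle|,1\}\,\mu(d\xi)\Big)^{1/2}.
\]
\end{lemma}

\begin{lemma}\label{pen}
Let $\xi\in V_i$, $1\le j\le K$ and $m=\xi_i-\xi_j$.
\begin{enumerate}[(i)]
\item For every $\rho\in(0,1)$, $T_\rho f_i^*(\xi)-T_\rho f_j^*(\xi)\ge c\rho\min\{m,1\}$.
\item For every $R>0$ there is $\rho_1(K,R)>0$ such that, if $\rho\le\rho_1$ and $|\xi_\HH|\le R$,
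\[
T_\rho f_i^*(\xi)-T_\rho f_j^*(\xi)\ge\frac{4K+1}{4K+2}\cdot\frac aK\,\rho\,m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ssc}]
Assume that $\Stab_\rho(f)\ge\Stab_\rho(f^*)$. We show that, after an orthogonal transformation, $f=f^*$ almost everywhere.

\smallskip\noindent\emph{Step 1: Localization.}
Let $z_i=\int\xi f_i\,d\mu$, and let $x=Kz$ be the quantizer formed by the centroids. Since $\sum_iz_i=0$, we may assume that $x\in\HH^K$, and that $x^*$ is a point of $\Sigma_K\cap\HH^K$ nearest to $x$. The optimal quantizer $x^*$ is stationary, so the moments of $f^*$ are $z^*=x^*/K$, and $\Gamma(x^*)=\frac K2|z^*|^2$. With $\psi_l(\xi)=\langle\xi,x_l\rangle-|x_l|^2/2$,
\begin{equation}\label{centroid}
\Gamma(x)\ge\int\sum_lf_l\psi_l\,d\mu=\frac K2|z|^2 .
\end{equation}
We have $\|f\|=1$, $\|f^{(0)}\|^2=1/K$ and $\|f^{(1)}\|=|z|$. Our assumption therefore gives $|z|^2\ge|z^*|^2-\rho$, so that $\D(x)-\min\D\le K\rho$.

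Since $|x|\le K$, Theorem \ref{main} and compactness in $\HH^K$ show that \eqref{growth}, taken in dimension $K-1$, applies to $x$ once $\rho$ is small enough. With $q=|z-z^*|^2$, this reads
\begin{equation}\label{local}
\Gamma(x)\le\Gamma(x^*)-q/4 .
\end{equation}

\noindent\emph{Step 2: The higher Hermite levels.}
Let $g=f-f^*$. Denote by $i(\xi)$ and $j(\xi)$ the cells of $f^*$ and of $f$ that contain $\xi$, and put
\[
m(\xi)=\xi_{i(\xi)}-\xi_{j(\xi)}\ge0,\qquad\ell=\int\min\{m,1\}\,d\mu .
\]
For each pair $i\neq j$, we apply Lemma \ref{trace} to the set $\{i(\cdot)=i,\ j(\cdot)=j\}$, with $\langle\xi,n\rangle=(\xi_i-\xi_j)/\sqrt2$. Summing over the pairs, we obtain
\begin{equation}\label{tr}
\int_{\{g\ne0\}}|h|\,d\mu\le C\|h\|_{1,2}\sqrt\ell .
\end{equation}
The Hermite expansion shows that $\|T_{1/2}h\|_{1,2}\le\|h\|$. By duality, \eqref{tr} gives $\|T_{1/2}g\|^2\le C\ell$. As $g^{(0)}=0$ and $\|g^{(1)}\|^2=q$, we deduce for $\rho\le1/4$ that
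\begin{equation}\label{high}
q\le C\ell,\qquad\langle g,T_\rho g\rangle\le\rho q+16\rho^2\|T_{1/2}g\|^2\le\rho q+C\rho^2\ell .
\end{equation}

\noindent\emph{Step 3: The first Hermite level.}
Let $R\ge1$ and $\Omega=\{|\xi_\HH|\le R\}$. We apply \eqref{tr} to the function $(1+|\xi_\HH|)\min\{(|\xi_\HH|-R+1)_+,1\}$ and get
\[
\int_{\Omega^c\cap\{g\ne0\}}(1+|\xi_\HH|)\,d\mu\le\eta(R)\sqrt\ell ,
\]
where $\eta(R)$ depends only on $K$ and $R$, and tends to $0$ as $R\to\infty$.

Consider the partition equal to $f$ on $\Omega$ and to $f^*$ on $\Omega^c$. As in \eqref{centroid},
\[
\Gamma(x)\ge\frac K2|z|^2+\int_{\Omega^c}\big(\psi_{i(\xi)}-\psi_{j(\xi)}\big)\,d\mu .
\]
On the one hand, $K\langle z^*,z-z^*\rangle=-a\int m\,d\mu$, so that
\[
\frac K2|z|^2=\Gamma(x^*)-a\int m\,d\mu+\frac K2q .
\]
On the other hand, $|x-x^*|=K\sqrt q$ is bounded, so that $\psi_{i(\xi)}-\psi_{j(\xi)}\ge a\,m-C\sqrt q\,(1+|\xi_\HH|)$. Both $\psi_{i(\xi)}-\psi_{j(\xi)}$ and $m$ vanish where $g=0$. Comparing with \eqref{local} and using $q\le C\ell$, we find
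\begin{equation}\label{first}
q\le\frac{4a}{2K+1}\int_\Omega m\,d\mu+C\eta(R)\,\ell .
\end{equation}

\noindent\emph{Step 4: Conclusion.}
Let $P=-\langle T_\rho f^*,g\rangle=\int(T_\rho f^*_{i(\xi)}-T_\rho f^*_{j(\xi)})\,d\mu$. By Lemma \ref{pen}, for $\rho\le\rho_1(K,R)$,
\[
\rho\,\ell\le CP,\qquad\rho\,\frac{4a}{2K+1}\int_\Omega m\,d\mu\le\frac{8K}{4K+1}P .
\]
Together with \eqref{high} and \eqref{first}, this yields
\[
0\le\Stab_\rho(f)-\Stab_\rho(f^*)=-2P+\langle g,T_\rho g\rangle\le-\Big(\frac{2}{4K+1}-C\eta(R)-C\rho\Big)P .
\]
We choose $R$ large and then $\rho_0(K)$ small, so that the bracket is positive. Then $P=0$, hence $\ell=0$, and $f=f^*$ almost everywhere.
\end{proof}

\section{Appendix}

\subsection{Appendix A: Proof of Lemma \ref{poly}}

We need a product inequality for centered log-concave functions. It belongs to the correlation inequalities of Nakamura and Tsuji \cite{NT25}, and it is the tool used in \cite{Mul26}. Neither the inequality nor the doubling argument that proves it is ours. We include the proof because we need the strict form.

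\begin{lemma}\label{corr}
Let $Y\sim\mathcal N(0,R)$, where $R$ is a correlation matrix. Let $p_1,\dots,p_K$ be bounded log-concave functions on $\R$ such that $p_i\phi$ is a probability density with mean $0$ and variance $v_i<1$. Then $I(p):=\E\prod_ip_i(Y_i)\ge1$, and the inequality is strict if $R\ne\mathbf I_K$.
\end{lemma}

\begin{proof}
If $R=\mathbf I_K$, then $I(p)=1$, so we assume that $R\ne\mathbf I_K$. Set
\[
Qp_i(s)=\int p_i\Big(\frac{s+w}{\sqrt2}\Big)p_i\Big(\frac{s-w}{\sqrt2}\Big)\phi(w)\,dw .
\]
This function is log-concave by Pr\'ekopa's theorem \cite{Pre73}. Moreover $(Qp_i)\phi$ is the density of $(X+X')/\sqrt2$, where $X$ and $X'$ are independent with density $p_i\phi$.

Let $Y'$ be an independent copy of $Y$. By rotation invariance,
\[
I(p)^2=\E\prod_ip_i\Big(\frac{Y_i+Y_i'}{\sqrt2}\Big)p_i\Big(\frac{Y_i-Y_i'}{\sqrt2}\Big).
\]
Given $Y$, the $i$-th factor is an even log-concave function of $Y_i'$, so its level sets are symmetric intervals. \v Sid\'ak's inequality \cite{Sid67} states that
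\[
\PP(|Y'_i|\le t_i\text{ for all }i)\ge\prod_i\PP(|Y_i'|\le t_i).
\]
Integrating over the levels gives $I(p)^2\ge I(Qp)$. By iteration, $I(p)^{2^k}\ge I(Q^kp)$.

By the local limit theorem for bounded densities \cite[Section XV.5]{Fel71}, $Q^kp_i(s)\to v_i^{-1/2}e^{-D_is^2/2}$ for every $s$, where $D_i=1/v_i-1>0$. With $D=\mathrm{diag}(D_i)$, Fatou's lemma gives
\[
\liminf_kI(Q^kp)\ge\bigg(\frac{\prod_i(1+D_i)}{\det(\mathbf I_K+D^{1/2}RD^{1/2})}\bigg)^{1/2}.
\]
The right-hand side exceeds $1$ by Hadamard's inequality, since $R$ is not diagonal. Hence $I(p)>1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{poly}]
We may assume that the exponent on the right-hand side is finite for some $h$. As a function of $h$, it is smooth on its open domain, and it tends to $-\infty$ at the boundary of this domain and at infinity. It is therefore enough to treat the case where $h$ is a maximizer.

Write $t_i-\langle h,n_i\rangle=b(s_i)$ and $r_i=r(s_i)$. The first order condition is $h=-\sum_ir_in_i$. Translating $Z$ by $h$ and setting $Y_i=\langle Z,n_i\rangle$, we get
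\[
\PP\big(\langle Z,n_i\rangle\le t_i\text{ for all }i\big)=e^{-|h|^2/2}\,\E\prod_ie^{r_iY_i}\mathbf 1_{\{Y_i\le b(s_i)\}} .
\]
Now
\[
e^{r_iw}\mathbf 1_{\{w\le b(s_i)\}}\phi(w)=e^{r_i^2/2}\phi(w-r_i)\mathbf 1_{\{w-r_i\le s_i\}} .
\]
This function has integral $e^{L(b(s_i))}$. After normalization, it is a density with mean $0$ and variance $v(s_i)<1$. Lemma \ref{corr} completes the proof.
\end{proof}

\subsection{Appendix B: Proof of Proposition \ref{propJ}}

Throughout this proof $K$ is large. Let $\delta=\sigma-a$ and
\[
U=\beta_\sigma(B)-B=\frac\delta\sigma\Big(\frac\delta2-\chi\Big),\qquad\text{so that}\qquad\E U=\frac{\delta^2}{2\sigma}
\]
by \eqref{mean}. We begin with a bound on the lower tail. Let $t\le\alpha$ and $N_t=Ky(t)$. On $\{B\le t\}$ we have $A(B)\le1+Ky(B)$ and $L'(B)\ge L'(\alpha)\ge\alpha/K\geq1/K$. Since $Ky(B)$ is standard exponential,
\begin{equation}\label{tail}
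\PP(B\le t)=e^{-N_t},\qquad\E\Big[\frac{A(B)}{L'(B)}\mathbf 1_{\{B\le t\}}\Big]\le K(2+N_t)e^{-N_t}.
\end{equation}

\smallskip\noindent\emph{Case (I): $0<|\delta|\le\varepsilon$.}
Here $\varepsilon\le1/16$ is an absolute constant to be chosen, and the constants $C$ in this case do not depend on it. We have
\[
|U|\le\frac{2|\delta|}{a}(\varepsilon+|\chi|)\le4|\delta|+\frac B4 .
\]

On $\{B>16|\delta|\}$, this gives $|U|\le B/2$. So $\kappa\le C(B+1/B)$ between $B$ and $B+U$. By Lemma \ref{lemB},
\[
\Big(B+\frac1B\Big)|U|\le\frac12+\frac{2\varepsilon}{a}(a+|\chi|)(\varepsilon+|\chi|)\le C+\frac{C|\zeta|}{a}.
\]
Hence, for $t$ between $B$ and $B+U$,
\[
\frac{|L''(t)|}{L'(B)}=\kappa(t)\frac{L'(t)}{L'(B)}\le C\Big(B+\frac1B\Big)e^{C(B+1/B)|U|}\le Ca\,e^{3|\zeta|/4}.
\]
Taylor's formula gives $\Delta_\sigma(B)/L'(B)\ge U-Ca\,e^{3|\zeta|/4}U^2$ on this event. Using Lemma \ref{lemB} again,
\[
\E\big[a\,e^{3|\zeta|/4}U^2\big]\le\frac{C\delta^2}{a}\big(\varepsilon^2+a^{-2}\big).
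\]

On $\{B\le16|\delta|\}$ we have $|U|\le1$, and $N:=N_{16|\delta|}\ge cK/\delta^2$ by Lemma \ref{lemL}(ii). By \eqref{tail}, the expectation of $A(B)/L'(B)+|U|$ on this event is at most $CK/N^2\le C\delta^4/K$.

Altogether,
\[
J_K(\sigma)\ge\frac{\delta^2}{2\sigma}-\frac{C\delta^2}{a}\big(\varepsilon^2+a^{-2}\big)-\frac{C\delta^4}{K}.
\]
We now fix $\varepsilon$ small enough. For large $K$, the right-hand side is then at least $\delta^2/(4a)$.

\smallskip\noindent\emph{Case (II): $|\delta|\ge\varepsilon$.}
The event $\{|\chi|\le\varepsilon/4\}$ has probability at least $1/2$ by Lemma \ref{lemB}. On this event,
\[
U\ge\frac{\delta^2}{4\sigma}\ge u_0:=\frac{\varepsilon^2}{8a},
\]
and $\kappa\le Ca$ on $[B,B+u_0]$. Therefore $\Delta_\sigma(B)/L'(B)\ge u_0e^{-Cau_0}$. It follows that the positive part of the integrand in \eqref{defJ} has expectation at least $c/a$. It remains to show that its negative part has expectation $o(1/a)$, uniformly in $\sigma$. This negative part is carried by $\{U<0\}$.

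If $\delta\le-\varepsilon$, then $U<0$ implies $B<t:=a-\varepsilon/2$. By Lemmas \ref{lemL}(iii) and \ref{lemB},
\[
N_t\ge e^{(\alpha^2-t^2)/2}\ge e^{\varepsilon a/4},\qquad K\le e^{a^2+C}.
\]
The bound in \eqref{tail} is thus $o(1/a)$.

If $\delta\ge\varepsilon$, then $U<0$ implies $B>a+\varepsilon/2$. For $t>a+\varepsilon/2$, the inequality of arithmetic and geometric means gives
\[
\beta_\sigma(t)^2\ge a^2+2a(t-a)\ge\alpha^2 .
\]
By Lemma \ref{lemL}(ii) and (iii),
\[
-K\Delta_\sigma(t)\le Ky(\beta_\sigma(t))\le e^{-(\beta_\sigma(t)^2-\alpha^2)/2}\le Ce^{-a(t-a)} .
\]
At $t=b(s)$, the density of $B$ equals $K\Phi(s)^KL'(t)/v(s)$, which is at most $2KL'(t)$ in this range. So the negative part has expectation at most
\[
C\int_{a+\varepsilon/2}^\infty e^{-a(t-a)}\,dt=\frac Ca\,e^{-\varepsilon a/2}=o(1/a).
\]
Hence $J_K(\sigma)\ge c/a$ in Case (II), and the proposition is proved. \qed

\subsection{Appendix C: Proofs of Lemmas \ref{trace} and \ref{pen}}

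\begin{proof}[Proof of Lemma \ref{trace}]
Write $\xi=sn+\xi'$ with $\xi'\perp n$. On $U\cap\{|s|>1\}$, the bound is the Cauchy--Schwarz inequality.

For fixed $\xi'$, let $U'=\{s\in[-1,1]:sn+\xi'\in U\}$. Its length satisfies $|U'|^2\le4\int_{U'}|s|\,ds$. In addition, $\sup_{|s|\le1}h^2\le C\int_{-1}^1(h^2+(\partial_sh)^2)\,ds$. Since $\phi$ is bounded above and below on $[-1,1]$,
\[
\int_{U'}|h|\,\phi\,ds\le C\Big(\int_{-1}^1\big(h^2+(\partial_sh)^2\big)\phi\,ds\Big)^{1/2}\Big(\int_{U'}|s|\,\phi\,ds\Big)^{1/2}.
\]
We integrate in $\xi'$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pen}]
Let $\rho'=\rho/\sqrt{1-\rho^2}\ge\rho$, and let $Z_1,\dots,Z_K$ be independent $\mathcal N(0,1)$ variables. Then $T_\rho f_j^*(\xi)$ is the probability that $l\mapsto\rho'\xi_l+Z_l$ is maximal at $j$. Conditioning on the value $s+\rho'\xi_i$ of the maximum, we get
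\[
T_\rho f_i^*(\xi)-T_\rho f_j^*(\xi)=\int_\R\prod_{l=1}^K\Phi\big(s+\rho'(\xi_i-\xi_l)\big)\,\big[r(s)-r(s+\rho'm)\big]\,ds .
\]
Since $\xi\in V_i$ and $r$ is decreasing, the right-hand side is at least
\[
\Theta(\rho m):=\int_\R\Phi(s)^K\big[r(s)-r(s+\rho m)\big]\,ds .
\]
The function $\Theta$ is increasing and positive on $(0,\infty)$. By Fatou's lemma and \eqref{mean},
\[
\liminf_{t\downarrow0}\frac{\Theta(t)}{t}\ge\int_\R\Phi^Krb\,ds=\frac{\E B}{K}=\frac aK .
\]
Hence $\Theta(t)\ge c\min\{t,1\}$, which gives (i). If $|\xi_\HH|\le R$, then $m\le2R$, and (ii) follows as well.
\end{proof}

\end{document}
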